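\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}{\mathrm{w}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Teo}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\numberwithin{equation}{section}

\title[Asymptotic metrics on nilpotent groups]{Asymptotic behavior of left-invariant metrics on nilpotent groups of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nilpotent group, asymptotic cone, Riemannian geometry, subRiemannian geometry, word metric}
\subjclass[2020]{20F69, 53C23, 53C17}

\begin{document}
\begin{abstract}
Two left-invariant geodesic distances on a nilpotent Lie group of step $s$ whose ratio tends to one at infinity are known to differ by $O(d^{1-1/s})$. We show that the best exponent is $1-1/(c_*\log s+O(1))$, where $c_*=0.373\dots$, for Riemannian, subFinsler and word metrics alike. We compute it exactly for $s\le5$ and for odd $s\le21$. In particular the exponent $1/2$, conjectured by Breuillard and Le Donne, fails from step $5$ on. We obtain analogous results for the difference between a Riemannian metric and its associated subRiemannian metric; in steps $3$ to $6$ the sharp bound is $O(d^{1/3})$.
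\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Pansu's theorem \cite{Pan}, the geometry of a nilpotent group at infinity is governed, to first order, by a norm on its abelianization. Two left-invariant distances $d$ and $d'$ that induce the same norm are \emph{asymptotic}, that is, $d/d'\to1$ at infinity. The size of $d-d'$ is a finer piece of information, which enters in the speed of convergence to the asymptotic cone and in the volume of large balls.

For the Heisenberg group, Le Donne, Nicolussi Golo and Sambusetti \cite{LNS} proved that asymptotic Riemannian or subRiemannian metrics have bounded difference, and that a Riemannian metric $d$ is within $O(1/d)$ of its associated subRiemannian metric. Le Donne, Nalon, Nicolussi Golo and Ryoo \cite{LNNR} extended both results to all groups of step two. They also showed that the second difference can be unbounded in the Engel group, which has step three.

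In step $s$, Breuillard and Le Donne \cite[Proposition 3.1 and Theorem 3.2]{BL} obtained the bound $O(d^{1-1/s})$ for subFinsler metrics, and the bound $O(d^{1-2/(3s)})$ for word metrics when $s\ge3$. They conjectured that the former can be replaced by $O(d^{1/2})$ in every step, and reported having checked this for $s\le4$; see \cite[Section 4]{BL}. Gianella \cite{Gia} proved that the volume of word balls has relative error $O(r^{-1/s})$. Recently, Le Donne, Nicolussi Golo and Tettamanti \cite{LNT} refined the exponent $1-1/s$ in terms of algebraic invariants of the group and of the distribution. For a Riemannian metric on a Carnot group their exponent is still $1-1/s$.

In this paper we extend the two comparison theorems of \cite{LNS} to every step. It turns out that the right gain in the exponent is neither $1/s$ nor $1/2$, but has order $1/\log s$.

\subsection{Detailed results}
Let $G$ be a simply connected nilpotent Lie group of step $s$, with neutral element $0$, Lie algebra $\g$ and abelianization map $\pi:\g\to\g/[\g,\g]$. All metrics are left-invariant. A \emph{subFinsler} metric $d$ is given by a generating subspace $V\subset\g$ and a norm on $V$. It is \emph{subRiemannian} if the norm is Euclidean, and \emph{Riemannian} if moreover $V=\g$. We denote by $B_d$ the image under $\pi$ of the unit ball of $V$. If $d$ is the word metric of a finite symmetric generating set $S$ of a lattice of $G$, then $B_d$ denotes the convex hull of $\pi(\log S)$.

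Our exponents come from an elementary optimization problem. A \emph{chain} is a sequence of integers $\mathbf a=(a_1,\dots,a_m)$, $m\ge1$, with $a_{i+1}>2a_i$. It is \emph{odd} if $a_2,\dots,a_m$ are odd. For $b\in\{2,3\}$ and $s\ge b$ set
\begin{gather*}
\theta(\mathbf a):=\sum_{i=1}^{m-1}\frac{a_{i+1}-2a_i}{a_{i+1}-1},\\
\sigma_b(s):=2+\max\{\theta(\mathbf a):\ a_1=b,\ a_m\le s\},
\end{gather*}
and define $\sigma_b^*(s)$ in the same way using only odd chains. In Appendix~\ref{app} we check that
\begin{gather}
\sigma_b(s)-\tfrac25\le\sigma_b^*(s)\le\sigma_b(s),\label{eq:gap}\\
\sigma_b(s)=c_*\log s+O(1),\qquad c_*:=\max_{q>2}\frac{1-2/q}{\log q}=0.373\dots,\label{eq:log}\\
\begin{aligned}
\sigma_2(s)&=\max\{2,\,3-\tfrac3{s-1}\}&&\text{for }2\le s\le21,\\
\sigma_3(s)&=\max\{2,\,3-\tfrac5{s-1}\}&&\text{for }3\le s\le32.
\end{aligned}\label{eq:small}
\end{gather}

\begin{Teo}\label{TEO1}
Let $d,d'$ be subRiemannian metrics on $G$, with $s\ge3$. The following are equivalent:
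\begin{enumerate}[label=(\alph*)]
\item there is $C>0$ such that $|d-d'|\le C(1+d)^{1-1/\sigma_3(s)}$;
\item $d$ and $d'$ are asymptotic;
\item $B_d=B_{d'}$.
\end{enumerate}
\end{Teo}

As in \cite{LNS,LNNR}, the metric $d_\infty$ \emph{associated} to a subRiemannian metric $d$ is obtained by restricting the scalar product to the orthogonal complement $V_\infty$ of $V\cap[\g,\g]$ in $V$.

\begin{Teo}\label{TEO2}
Let $d$ be a subRiemannian metric on $G$, with $s\ge3$. There is $C>0$ such that
\[
0\le d_\infty-d\le C(1+d)^{1-1/(\sigma_3(s)-1/2)} .
\]
\end{Teo}

Without scalar products the exponent is slightly different.

\begin{Teo}\label{TEO3}
Let $s\ge2$, and let each of $d,d'$ be either a subFinsler metric on $G$ or a word metric on a lattice of $G$. If $B_d=B_{d'}$, then there is $C>0$ such that, wherever both metrics are defined,
\[
|d-d'|\le C(1+d)^{1-1/\sigma_2(s)} .
\]
\end{Teo}

Each of the three estimates has a converse, in which $\sigma_b$ is replaced by $\sigma_b^*$.

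\begin{Teo}\label{TEO4}
Let $F$ be the free nilpotent Lie group of rank $3$ and step $s\ge3$. In each of the following cases there are metrics $d,d'$ of the stated kind with $B_d=B_{d'}$, a constant $c>0$, and a diverging sequence of points $p\in F$ along which
\[
d(0,p)-d'(0,p)\ge c\,d(0,p)^{1-1/\sigma}.
\]
\begin{enumerate}[label=(\alph*)]
\item Both metrics are Riemannian, and $\sigma=\sigma_3^*(s)$.
\item The metric $d'$ is Riemannian, $d=d'_\infty$, and $\sigma=\sigma^*_3(s)-\frac12$.
\item Both metrics are subFinsler, or both are word metrics on one lattice, and $\sigma=\sigma_2^*(s)$. Here $s=2$ is also allowed.
\end{enumerate}
\end{Teo}

By \eqref{eq:gap} and \eqref{eq:log}, in each of the three problems the best exponent is $1-1/(c_*\log s+O(1))$. By \eqref{eq:small}, Theorems~\ref{TEO1} and~\ref{TEO2} are exactly sharp for $3\le s\le7$ and for odd $s\le31$, and Theorem~\ref{TEO3} is exactly sharp for $2\le s\le5$ and for odd $s\le21$. Here are some of the optimal exponents.
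\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ccccc}
\text{step}&3&4&5&7&9\\\hline
\text{Theorem~\ref{TEO1}}&1/2&1/2&1/2&7/13&11/19\\
\text{Theorem~\ref{TEO2}}&1/3&1/3&1/3&2/5&7/15\\
\text{Theorem~\ref{TEO3}}&1/2&1/2&5/9&3/5&13/21
\end{array}
\]
Thus the conjectured bound $O(d^{1/2})$ fails in every step $s\ge5$, and it fails for Riemannian metrics in every step $s\ge7$. No exponent smaller than $1$ works in all steps.

\begin{Cor}\label{COR}
Let $G$ be a Carnot group of step $s\ge3$ and homogeneous dimension $D$. Let $d$ be a subFinsler metric on $G$ or a word metric on a lattice, and let $d_{CC}$ be the Carnot metric with $B_{d_{CC}}=B_d$. Then the $d$-ball of radius $r$, with the metric $d/r$, is at Gromov--Hausdorff distance $O(r^{-1/\sigma_2(s)})$ from the unit ball of $d_{CC}$. Its Haar measure (its cardinality, for a lattice) is $c\,r^D+O(r^{D-1/\sigma_2(s)})$ for some $c>0$.
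\end{Cor}

The upper bounds rest on one observation. Small errors in a direction of weight $a$, spread along a piece of path, can be gathered at boundedly many points, where they are cheap to correct. Doing so creates new errors, but these are quadratically small and have weight greater than $2a$. Hence there are only about $\log s$ generations of errors. The examples are built so that every generation has to be paid for.

Several ingredients come from earlier work. Cutting a path into pieces and correcting each of them is the method of \cite{Pan,BL,Bod}. In step two, reduction to boundedly many letters goes back to Stoll \cite{Sto}. The Fourier perturbation in Section~\ref{sec:riem} is adapted from \cite{LNNR}. Our examples combine the vertical drift used in \cite{Bre,BL} with the rigidity of the Engel group exploited in \cite{Bod,LNNR}. Integrals of squares of iterated primitives are known in control theory as quadratic obstructions; see \cite{BM}.

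Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:fins} contains the main construction and the proofs of Theorem~\ref{TEO3} and Corollary~\ref{COR}. Section~\ref{sec:riem} leads to Theorems~\ref{TEO1} and~\ref{TEO2}, and Section~\ref{sec:sharp} to Theorem~\ref{TEO4}. The numbers $\sigma_b(s)$ are studied in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prel}

\subsection{Definitions}
Let $\g^1=\g$ and $\g^{j+1}=[\g,\g^j]$, and set $n=\dim\g$. We write $e^X=\exp X$, and $\pi(p)=\pi(\log p)$ for $p\in G$. Let $d$ be a subFinsler or word metric, and let $\Gamma$ be its domain, which is either $G$ or a lattice.

Fix a basis $W_1,\dots,W_n$ of $\g$ with weights $\wt(1)\le\dots\le\wt(n)$, such that $\g^j$ is spanned by the $W_k$ with $\wt(k)\ge j$. We can and do require $e^{W_k}\in\Gamma$; see \cite[Chapter 5]{CG}. We shall use the classical distortion estimate \cite{Gui}:
\begin{equation}\label{eq:dist}
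d(0,e^{tW_k})\le C(1+|t|)^{1/\wt(k)}\qquad\text{whenever }e^{tW_k}\in\Gamma .
\end{equation}
Constants $C,c>0$ may change from line to line. They depend only on the group, the metrics, the basis, and the constant $A$ when one appears in the hypotheses.

\subsection{Controls and rescaled norms}
For $f\in L^1([0,T],\g)$, let $\End(f)$ be the endpoint of the curve from $0$ whose left-invariant velocity, or \emph{control}, is $f$. A finite product of exponentials is the case of a piecewise constant control. If $\gamma$ is the curve from $0$ with control $u$, differentiation gives
\begin{equation}\label{eq:var}
\End(u+f)=\End(\Ad_\gamma f)\cdot\End(u).
\end{equation}
For $\ell\ge1$ define
\[
\Big|\sum x_kW_k\Big|_\ell:=\sum\ell^{-\wt(k)}|x_k|,\qquad |\cdot|:=|\cdot|_1 .
\]
Since $[\g^i,\g^j]\subset\g^{i+j}$, we have $|[X,Y]|_\ell\le C|X|_\ell|Y|_\ell$ with $C$ independent of $\ell$.

\begin{Lem}\label{lem:bch}
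The following hold uniformly in $\ell\ge1$.
\begin{enumerate}[label=(\roman*)]
\item If $r:=\int|f|_\ell\le A$, then $\log\End(f)=\int f+R$, where $|R|_\ell\le Cr^2$ and $R$ lies in the span of the brackets of length at least two of values of $f$. Moreover $R\equiv\frac12\iint_{t<t'}[f(t),f(t')]$ modulo $\g^3$.
\item If $|\log h|_\ell\le A$, then $|\Ad_hX|_\ell\le C|X|_\ell$ for all $X\in\g$.
\item If $E\in\g^j$ and $|E|_\ell\le A$, then $e^E=\prod_{\wt(k)\ge j}e^{t_kW_k}$ with $|t_k|\le C|E|_\ell\,\ell^{\wt(k)}$.
\end{enumerate}
\end{Lem}
\begin{proof}
The continuous Campbell--Hausdorff formula \cite{Str} expresses $\log\End(f)$ as a universal linear combination of iterated integrals of brackets of values of $f$, and its first two terms are those displayed. Only brackets of length at most $s$ occur, which gives (i). For (ii), expand $\Ad_h=e^{\operatorname{ad}\log h}$. For (iii), suppose that $E$ lies in the span of $W_k,\dots,W_n$, and let $t_k$ be its $W_k$-coordinate. By (i), $e^{-t_kW_k}e^E=e^{E'}$ with $E'$ in the span of $W_{k+1},\dots,W_n$ and $|E'|_\ell\le C|E|_\ell$. Now iterate.
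\end{proof}

\subsection{Words}
A \emph{horizontal letter} is an element $\gamma\in\Gamma$ with $0<d(0,\gamma)\le1$. It satisfies $|\log\gamma|_\ell\le Cd(0,\gamma)/\ell$. A \emph{vertical letter} of weight $j\ge2$ is a symbol $e^{tW_k}$ with $t\in\R$ and $\wt(k)=j$. A \emph{word} is a finite sequence of letters, and its \emph{value} is their product in $G$.

The \emph{length} $\Lambda$ of a word is the sum of $d(0,\gamma)$ over its horizontal letters. Its \emph{mass} $M_j$ is the sum of $|t|$ over its vertical letters of weight $j$. We may split a vertical letter into shorter ones without changing the value or the masses. Every $p\in\Gamma$ is the value of a word of length $d(0,p)$ with no vertical letters.

\section{Comparison between subFinsler or word metrics}\label{sec:fins}

All our upper bounds come from the next proposition, which removes the vertical letters of a word at a small relative cost $\kappa$.

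\begin{Prop}\label{prop:main}
Let $b\in\{2,3\}$ with $b\le s$. Let $L,\lambda\ge1$ and $\kappa\in(0,1]$ satisfy
\begin{equation}\label{eq:param}
\kappa^b\lambda^{b-1}\ge1,\qquad\lambda\,\kappa^{2-\sigma_b(s)}\le L .
\end{equation}
Let $p\in G$ be the value of a word of length $\Lambda\le AL$ that has no vertical letters of weight less than $b$, and whose masses satisfy
\[
M_j\le AL\,\kappa^j\lambda^{j-1}\qquad(b\le j\le s).
\]
Then there is $p'\in\Gamma$ such that $|\log(p^{-1}p')|\le C$ and
\[
d(0,p')\le\Lambda+C\kappa L .
\]
If $\Gamma=G$, one can take $p'=p$.
\end{Prop}

\begin{proof}
For $b\le j\le s$ define the scale $\ell_j:=\lambda\kappa^{2-\sigma_b(j)}$. By \eqref{eq:param},
\[
\kappa^{-1}\le\lambda=\ell_b\le\ell_{b+1}\le\dots\le\ell_s\le L .
\]
If $b\le a$ and $2a<j\le s$, we may append $j$ to a chain that realizes $\sigma_b(a)$. This gives $\sigma_b(j)\ge\sigma_b(a)+\frac{j-2a}{j-1}$, that is,
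\begin{equation}\label{eq:scales}
\kappa^{2a}\ell_a^{\,j-1}\le\kappa^j\ell_j^{\,j-1}.
\end{equation}

We remove the directions $W_k$ with $\wt(k)\ge b$ one at a time, in increasing order of $k$. When we come to a direction $W=W_k$ of weight $a$, the word will contain no vertical letters in earlier directions, its length will be at most $CL$, and we will have
\begin{equation}\label{eq:inv}
M_j\le CL\,m_j,\qquad m_j:=\min\{\kappa^j\ell_j^{\,j-1},\ \ell_a^{\,j-1}\}\qquad(a\le j\le s).
\end{equation}
This holds at the start, and the condition becomes weaker as $a$ increases. Note that $1\le m_a\le\dots\le m_s$, by \eqref{eq:param} and because $\kappa\ell_j\ge1$. It suffices to remove $W$ so that \eqref{eq:inv} is preserved up to the constant, the length grows by at most $C\kappa L$, and the value changes by a bounded right factor, which is trivial if $\Gamma=G$. Set $\ell:=\ell_a$.

\medskip
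\textsc{Step 1: cutting.}
Give size $d(0,\gamma)/\ell$ to a horizontal letter $\gamma$, size $|t|/(\kappa\ell)^a$ to a vertical letter $e^{tW_{k'}}$ of weight $a$, and size $|t|/\ell^j$ to one of weight $j>a$. By \eqref{eq:inv} the total size is at most $CL/\ell$. Split the vertical letters so that every letter has size at most $1$. Since $\ell\le L$, we can then cut the word into at most $CL/\ell$ consecutive pieces, each of size at most $2$.

\medskip
\textsc{Step 2: gathering.}
Consider one piece, and let $e^{t_1W},\dots,e^{t_NW}$ be its letters in the direction $W$, so that $\sum|t_i|\le2(\kappa\ell)^a$. Let $h_i$ be the product of the other letters of the piece that precede $e^{t_iW}$, and let $h$ be the product of all the other letters of the piece. The value of the piece is
\[
e^{t_1v_1}\cdots e^{t_Nv_N}\,h,\qquad v_i:=\Ad_{h_i}W .
\]
By Lemma~\ref{lem:bch} we have $|\log h_i|_\ell\le C$ and $|v_i|_\ell\le C\ell^{-a}$. Since $v_i\in W+\g^{a+1}$ and $[W,W]=0$,
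\begin{equation}\label{eq:double}
[v_i,v_{i'}]\in\g^{2a+1}\qquad\text{for all }i,i'.
\end{equation}

As in Carath\'eodory's theorem, there are reals $t'_i$, at most $n$ of them nonzero, with
\[
\sum t_i'v_i=\sum t_iv_i,\qquad\sum|t_i'|\le\sum|t_i| .
\]
Indeed, as long as more than $n$ coefficients are nonzero, the corresponding $v_i$ satisfy a linear relation. We move the coefficients along this relation, in a direction in which the sum of their absolute values does not increase, until one of them vanishes.

Apply Lemma~\ref{lem:bch}(i) to the product $(\prod e^{t_iv_i})(\prod e^{t_i'v_i})^{-1}$. Its linear term vanishes. By \eqref{eq:double}, the product equals $e^E$ with
\[
E\in\g^{2a+1},\qquad|E|_\ell\le C\kappa^{2a}.
\]
We replace each $t_i$ by $t_i'$, and we put in front of the piece the vertical letters that Lemma~\ref{lem:bch}(iii) provides for $e^E$. The value of the piece is unchanged.

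Do this in every piece. The mass $M_j$ grows only if $j>2a$, and then by at most $CL\kappa^{2a}\ell^{j-1}$. By \eqref{eq:scales}, this preserves \eqref{eq:inv}. The word now has at most $CL/\ell$ letters $e^{tW}$, each with $|t|\le2(\kappa\ell)^a$.

\medskip
\textsc{Step 3: rounding.}
This step is performed only when $\Gamma$ is a lattice. In that case the number of horizontal letters equals the length. Split the vertical letters in directions other than $W$ so that each has $|t|\le1$. We read the word from left to right, carrying a factor $e^{\varrho W}$ with $\varrho\in[0,1)$; initially $\varrho=0$. At a letter $e^{tW}$ we write
\[
e^{\varrho W}e^{tW}=e^{\lfloor\varrho+t\rfloor W}e^{\varrho'W},\qquad\varrho'\in[0,1).
\]
At any other letter $g$ we write
\[
e^{\varrho W}g=g\,g'\,e^{\varrho W},\qquad g':=g^{-1}e^{\varrho W}ge^{-\varrho W}.
\]
If $g$ is horizontal, then $\log g'\in\g^{a+1}$ and $|\log g'|\le C$. If $g=e^{tW_{k'}}$ has weight $j'$, then $\log g'\in\g^{a+j'}$ and $|\log g'|\le C|t|$. We expand $g'$ in vertical letters by Lemma~\ref{lem:bch}(iii), at scale $1$.

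Altogether, $M_j$ grows for $j>a$ by at most $C(L+\sum_{j'<j}M_{j'})\le CLm_j$. So \eqref{eq:inv} persists. We discard the factor $e^{\varrho W}$ that is left at the right end of the word.

\medskip
\textsc{Step 4: conversion.}
Every remaining letter $e^{tW}$ belongs to $\Gamma$ and has $|t|\le3(\kappa\ell)^a$. By \eqref{eq:dist} it is the value of a horizontal word of length at most $C\kappa\ell$, which we substitute for it. There are at most $CL/\ell$ such letters, so the length grows by at most $C\kappa L$. This removes the direction $W$.

After at most $n$ rounds only horizontal letters are left, and their product is the required point $p'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TEO3}]
Let $p\neq0$ lie in both domains, and set $L:=\lceil d'(0,p)\rceil$. Choose points $0=p_0,\dots,p_L=p$ with $d'(p_{i-1},p_i)\le1$. Then $\pi(p_{i-1}^{-1}p_i)\in B_{d'}=B_d$.

We claim that there are $\gamma_i\in\Gamma$, with $d(0,\gamma_i)\le1$, such that the differences $\pi(p_i)-\pi(\gamma_1\cdots\gamma_i)$ are uniformly bounded. If $d$ is subFinsler, we can make them zero. If $d$ is the word metric of $S$, write $\pi(p_{i-1}^{-1}p_i)$ as a convex combination $\sum_{\gamma\in S}c_{i,\gamma}\pi(\gamma)$, and choose $\gamma_i$ recursively as an element $\gamma$ that maximizes
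\[
\sum_{i'\le i}c_{i',\gamma}-\#\{i'<i:\gamma_{i'}=\gamma\}.
\]
These numbers add up to $1$, so their maximum is positive. By induction, the numbers $\sum_{i'\le i}c_{i',\gamma}-\#\{i'\le i:\gamma_{i'}=\gamma\}$ are all greater than $-1$. As they add up to $0$, they are bounded by $\#S$ in absolute value. The claim follows.

Multiplying each $p_i$ on the right by a bounded element, we get points $\tilde p_i$ with $\tilde p_0=0$ and $\pi(\tilde p_i)=\pi(\gamma_1\cdots\gamma_i)$. Then $\tilde p_{i-1}^{-1}\tilde p_i=\gamma_ie^{E_i}$, with $E_i\in\g^2$ bounded. Hence $\tilde p_L$ is the value of a word of length at most $L$ with all masses at most $CL$.

Apply Proposition~\ref{prop:main} with $b=2$, $\kappa=L^{-1/\sigma_2(s)}$ and $\lambda=\kappa^{-2}$. Both conditions in \eqref{eq:param} are equalities, and $\kappa^j\lambda^{j-1}=\kappa^{2-j}\ge1$. The resulting point $p'$ differs from $p$ by a bounded element of $\Gamma$. Therefore
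\[
d(0,p)\le d'(0,p)+C(1+d'(0,p))^{1-1/\sigma_2(s)}.
\]
We conclude by exchanging $d$ and $d'$ and using left-invariance.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
Set $\varepsilon=r^{-1/\sigma_2(s)}$, and apply Theorem~\ref{TEO3} to $d$ and $d_{CC}$. Since $\Gamma$ is cocompact, the Carnot dilation $\delta_{1/r}$ maps the $d$-ball of radius $r$ onto a set at Hausdorff distance $O(\varepsilon)$ from the unit ball of $d_{CC}$. It distorts $d/r$ by $O(\varepsilon)$. Moreover the $d$-ball, multiplied on the right by a bounded fundamental domain if $\Gamma$ is a lattice, lies between the $d_{CC}$-balls of radii $r(1\pm C\varepsilon)$. The measure of a $d_{CC}$-ball is proportional to the $D$-th power of its radius.
\end{proof}

\section{Comparison between subRiemannian metrics}\label{sec:riem}

For a Euclidean norm, errors of weight two can be absorbed by oscillations orthogonal to the path. This allows us to start the chain at $b=3$. In this section $s\ge3$ and $\tau:=\sigma_3(s)$.

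\begin{Prop}\label{prop:riem}
Let $d$ be a subRiemannian metric whose horizontal space $(V,\|\cdot\|)$ is a complement of $\g^2$. Let $L\ge1$ and $L^{-1/(2\tau-1)}\le\beta\le1$. Suppose that $u:[0,L]\to V$ and $w:[0,L]\to\g^2$ are measurable, with
\[
\|u\|\le1,\qquad|w|\le A,\qquad\int_0^L|w|\le A\beta L .
\]
Then
\[
d(0,\End(u+w))\le\frac12\int_0^L(1+\|u\|^2)+CL\,(\beta/L)^{1/\tau}.
\]
\end{Prop}

\begin{proof}
Set $\kappa:=(\beta/L)^{1/\tau}$ and $\lambda:=\beta\kappa^{-2}$. The lower bound on $\beta$ means that $\kappa\le\beta^2$. Hence $\kappa^3\lambda^2\ge1$ and $\lambda\kappa^{2-\tau}=L$, which is \eqref{eq:param} for $b=3$. Also $1\le\beta/\kappa\le L$, so we can divide $[0,L]$ into intervals of equal length $\ell\in[\beta/\kappa,2\beta/\kappa]$.

Consider one such interval $J$, translated to $[0,\ell]$, and restrict $u$ and $w$ to it. Let $\gamma$ be the curve from $0$ with control $u$, and set $r_J:=\ell^{-2}\int_J|w|\le A$. By Lemma~\ref{lem:bch} we have $|\log\gamma(t)|_\ell\le C$, and
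\[
\End(\Ad_\gamma w)=e^E,\qquad E\in\g^2,\quad|E|_\ell\le Cr_J .
\]
Fix, once and for all, pairs $U_\nu,U_\nu'\in V$ whose brackets form a basis of $\g^2/\g^3$, and pairwise disjoint sets $K_\nu$ of $n+2$ positive integers each. After exchanging $U_\nu$ and $U'_\nu$ where necessary,
\[
E\equiv\sum_\nu\alpha_\nu[U_\nu,U_\nu']\pmod{\g^3},\qquad0\le\alpha_\nu\le C\ell^2r_J .
\]
Following \cite{LNNR}, we look for a perturbation $v=\sum_\nu v_\nu$ of the form
\[
v_\nu(t)=\sum_{k\in K_\nu}c_k\Big(\cos\frac{2\pi kt}\ell\,U_\nu+\sin\frac{2\pi kt}\ell\,U'_\nu\Big),\qquad c_k\in\R .
\]
The conditions $\int_J\Ad_\gamma v_\nu=0$ and $\int_J\langle u,v_\nu\rangle=0$ are $n+1$ homogeneous linear equations in $n+2$ unknowns. We take a nonzero solution and scale it so that $\sum_{k\in K_\nu}c_k^2\ell^2/(4\pi k)=\alpha_\nu$. Then $\|v\|^2\le Cr_J$, and by orthogonality of the trigonometric system
\[
\frac12\iint_{t<t'}[v(t),v(t')]=\sum_\nu\alpha_\nu[U_\nu,U'_\nu].
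\]
Since $\int_J\Ad_\gamma v=0$ and $\int_J|\Ad_\gamma v|_\ell\le C\sqrt{r_J}$, Lemma~\ref{lem:bch}(i) gives $\End(\Ad_\gamma v)=e^{E'}$ with $|E'|_\ell\le Cr_J$ and $E'\equiv E$ modulo $\g^3$. By \eqref{eq:var},
\[
\End(u+w)=e^{E''}\End(u+v),\qquad E''\in\g^3,\quad|E''|_\ell\le Cr_J .
\]
The control $u+v$ is horizontal, and its length is
\[
\int_J\|u+v\|\le\frac12\int_J(1+\|u+v\|^2)\le\frac12\int_J(1+\|u\|^2)+C\ell r_J .
\]

Now concatenate over all intervals $J$, expanding each $e^{E''}$ by Lemma~\ref{lem:bch}(iii). Since $\sum_Jr_J\le A\beta L/\ell^2$, the endpoint of the original control is the value of a word with no vertical letters of weight two, such that
\[
\Lambda\le\frac12\int_0^L(1+\|u\|^2)+C\kappa L,\qquad M_j\le C\beta L\ell^{j-2}\le CL\kappa^j\lambda^{j-1}.
\]
Proposition~\ref{prop:main} with $b=3$ completes the proof.
\end{proof}

In the next two proofs it suffices to treat distances at least $1$ from $0$, because all the metrics involved are left-invariant and have the same bounded sets.

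\begin{proof}[Proof of Theorem~\ref{TEO1}]
Clearly (a) implies (b). That (b) implies (c) is part of \cite[Proposition 3.1]{BL}. Assume (c), and take a unit speed $d'$-geodesic from $0$ to $p$, of length $L\ge1$. Write its control as $u+w$, with $u\in V_\infty$ and $w\in\g^2$; here $V_\infty$ is the horizontal space of $d_\infty$. The map $\pi$ sends the unit ball of $V_\infty$ bijectively onto $B_d=B_{d'}$. So $\|u\|\le1$, and $w$ is bounded by a constant. Proposition~\ref{prop:riem}, applied to $d_\infty$ with $\beta=1$, gives
\[
d(0,p)\le d_\infty(0,p)\le L+CL^{1-1/\tau}.
\]
By symmetry we obtain (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TEO2}]
The first inequality holds because $V_\infty\subset V$. For the second, take a unit speed $d$-geodesic from $0$ to $p$, of length $L\ge1$. Its control is $u+w$ with $u\in V_\infty$, $w\in V\cap\g^2$ and $\|u\|^2+\|w\|^2=1$. Define $\beta_0\in[0,1]$ by $\beta_0^2L=\int\|w\|^2$, and set $\beta:=\max\{\beta_0,L^{-1/(2\tau-1)}\}$. By Cauchy--Schwarz, $\int|w|\le C\beta L$. Proposition~\ref{prop:riem} gives
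\[
\frac{d_\infty(0,p)-L}L\le C(\beta/L)^{1/\tau}-\frac{\beta_0^2}2 .
\]
If $\beta>\beta_0$, then $(\beta/L)^{1/\tau}=L^{-2/(2\tau-1)}$. If $\beta=\beta_0$, Young's inequality bounds the right-hand side by $CL^{-2/(2\tau-1)}$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

Let $X_1,X_2,Y$ be free generators of the Lie algebra $\ff$ of $F$, and set $Z:=[X_1,X_2]$. On the span of $X_1,X_2,Y$ we consider the $\ell^1$ norm and the Euclidean norm. We denote the corresponding Carnot metrics by $d_2$ and $d_3$, respectively.

\begin{Prop}\label{prop:lower}
For $b\in\{2,3\}$ and $s\ge b$ there is $c>0$ such that
\[
d_b(0,e^{Y+\epsilon Z})\ge1+c\,\epsilon^{1/\sigma_b^*(s)}\qquad\text{for all }\epsilon\in(0,1].
\]
\end{Prop}

\subsection{A tower of functionals}
Fix an odd chain with $a_1=b$, $a_m\le s$ and $2+\theta=\sigma_b^*(s)$, where $\theta=\theta(\mathbf a)$. Write
\[
a_{i+1}=2(a_i+k_i)+1,\qquad k_i\ge0 .
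\]
In this section constants depend only on the chain, and $|\cdot|$ is the Euclidean norm.

Take a horizontal curve from $0$ to $e^{Y+\epsilon Z}$, parametrized by $d_b$-arc length on $[0,T]$. Write its control as $\dot x_1X_1+\dot x_2X_2+\dot yY$, where $x=(x_1,x_2)$ and $y$ vanish at $0$. We assume that $T\le1+\kappa$ with $\kappa>0$, and we must prove
\begin{equation}\label{eq:goal}
\epsilon\le C\kappa^{2+\theta}.
\end{equation}
Since $\epsilon\le1$, we may assume that $\kappa$ is smaller than any given constant.

For a function $f$ on $[0,T]$ set $(If)(t):=\int_0^tf\dd y$. Define
\[
z(t):=\int_0^tx_1\dd x_2,\qquad\xi:=z-\epsilon y,\qquad
q_1:=\begin{cases}(\xi,\ Ix)&\text{if }b=2,\\(I|x|^2,\ I\xi)&\text{if }b=3,\end{cases}
\]
and recursively
\[
f_i:=I^{k_i}q_i,\qquad q_{i+1}:=I|f_i|^2\qquad(1\le i<m).
\]
We also set $f_0:=x$. Give weight $1$ to $x$ and $y$, weight $2$ to $z$, and weight $a_i+j$ to $I^jq_i$. Then $f_i$ has weight $\omega_i:=a_i+k_i$ for $i\ge1$, and $f_0$ has weight $\omega_0:=1$. Since $T\le2$ and $\epsilon\le1$, all these functions are bounded by a constant.

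\begin{Lem}\label{lem:end}
We have $y(T)=1$, $\xi(T)=0$ and $q_m(T)=0$.
\end{Lem}
\begin{proof}
Consider a space with coordinates $x_1,x_2,y,z$, and one more coordinate for each component, other than $\xi$, of $q_m$ and of the functions $I^jq_i$ with $i<m$ and $0\le j\le k_i$. Each new coordinate $\zeta$ was defined as $IP_\zeta$, where $P_\zeta$ is a polynomial in the coordinates whose weighted degree is less than the weight of $\zeta$. Our functions form the integral curve from the origin of $\dot x_1\hat X_1+\dot x_2\hat X_2+\dot y\hat Y$, where
\[
\hat X_1=\partial_{x_1},\qquad\hat X_2=\partial_{x_2}+x_1\partial_z,\qquad\hat Y=\partial_y+\sum_\zeta P_\zeta\,\partial_\zeta .
\]
These fields lower the weighted degree of polynomials, and all coordinates have weight at most $s$. So their brackets of length greater than $s$ vanish, and we get a homomorphism from $\ff$ to a Lie algebra of triangular, hence complete, vector fields. It integrates to a right action of $F$. Consequently the endpoint of an integral curve depends only on the endpoint of the control in $F$.

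We may therefore compute with the constant control $Y+\epsilon Z$ on $[0,1]$. Since $[\hat X_1,\hat X_2]=\partial_z$, its integral curve has $x=0$, $y=t$ and $z=\epsilon t$. Thus $\xi$ and all the $q_i$ vanish identically along it.
\end{proof}

\subsection{Control of the backward motion}
The function $q_{i+1}$ can decrease only while $y$ does. To measure this, we introduce the nonnegative measure
\[
\dd\mu:=(1-\dot y)\dd t=\dd t-\dd y,\qquad\mu([0,T])=T-1\le\kappa .
\]
Because the curve has unit speed, for every interval $J$
\begin{equation}\label{eq:speed}
\int_J|\dot x|^2\dd t\le2\mu(J),\qquad\text{and}\qquad\int_J|\dot x|\dd t\le\mu(J)\quad\text{if }b=2 .
\end{equation}

\begin{Lem}\label{lem:local}
There are $\eta>0$ and $C$ such that, for every interval $Q\subset[0,T]$ of length $h$ with $\mu(Q)\le\eta h$, and for $0\le i<m$,
\[
\sup_Q|f_i|^2\le C\Big(\frac1h\int_Q|f_i|^2\dd t+h^{2\omega_i}\Big).
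\]
\end{Lem}
\begin{proof}
For $i=0$ this holds because $x$ is $1$-Lipschitz. Let $i\ge1$. Divide $t$ and $\epsilon$ by $h$, and divide each function of weight $j$ by $h^j$. This preserves the defining relations, so we may assume $Q=[t_0,t_0+1]$, provided that our constants do not depend on $\epsilon$.

Set $\hat y:=y-y(t_0)$, so that $|\hat y|\le1$ and $|\hat y(t)-(t-t_0)|\le\eta$ on $Q$. We define polynomials $\bar q_i,\bar f_i$ in one variable $r$ by the same recursion as $q_i,f_i$, with three changes: $x$ is replaced by the constant $x(t_0)$; $\xi$ is replaced by $\xi(t_0)-\epsilon r$; and $If$ is replaced by the primitive of $\bar f$ that takes the value $(If)(t_0)$ at $r=0$. Their degrees are bounded in terms of the chain.

Let $S_i:=\sup_{[-1,1]}|\bar f_i|$. The derivative of order $k_{i+1}+1$ of $\bar f_{i+1}$ is $|\bar f_i|^2$. The derivative of order $k_1+1$ of $\bar f_1$ has $x(t_0)$ or $|x(t_0)|^2$ among its components. Since all norms on polynomials of bounded degree are equivalent,
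\begin{equation}\label{eq:S}
|x(t_0)|\le C(1+S_1),\qquad S_i^2\le CS_{i+1}.
\end{equation}

We claim that on $Q$
\begin{equation}\label{eq:approx}
|f_i-\bar f_i(\hat y)|\le C\sqrt\eta\,(1+S_i).
\end{equation}
By \eqref{eq:speed}, $\int_Q|\dot x|\le\sqrt{2\eta}$. Hence the oscillations on $Q$ of $x$, $|x|^2$ and $z$ are at most $C\sqrt\eta\,(1+|x(t_0)|)$. Next, if $|f-\bar f(\hat y)|\le\delta$ on $Q$, then the same bound holds for $If$ and the corresponding primitive of $\bar f$, because $|\dot y|\le1$. Together with \eqref{eq:S}, this gives \eqref{eq:approx} for $i=1$. If \eqref{eq:approx} holds for $i$, then
\[
\big||f_i|^2-|\bar f_i(\hat y)|^2\big|\le C\sqrt\eta\,(1+S_i)^2\le C\sqrt\eta\,(1+S_{i+1}),
\]
and $k_{i+1}+1$ integrations give \eqref{eq:approx} for $i+1$.

Finally, $|\bar f_i(\hat y(t))-\bar f_i(t-t_0)|\le C\eta S_i$. Therefore
\[
\|f_i\|_{L^2(Q)}\ge cS_i-C\sqrt\eta\,(1+S_i),\qquad\sup_Q|f_i|\le C(1+S_i).
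\]
The lemma follows by choosing $\eta$ small.
\end{proof}

Fix an integer $K\ge a_m(1+\theta)+2$. For an interval $J=[t_0,t_1]$ of length $\ell$ with $\mu(J)\le\ell/12$, define a cut-off function on $\R$ by
\[
\Phi_J:=\phi^K,\qquad\phi(r):=\ell^{-2}\max\{(r-y(t_0))(y(t_1)-r),\,0\}.
\]
The function $\phi$ is $1/\ell$-Lipschitz and takes values in $[0,1]$. For $0\le j<K$, the derivative $\Phi_J^{(j)}$ is bounded by $C\ell^{-j}$ and vanishes at $y(t_0)$ and $y(t_1)$. Moreover,
\begin{equation}\label{eq:cut}
\Phi_J(y)\ge c\ \text{ on the middle third of }J,\qquad\int_J\Phi_J(y)\dd y\ge c\ell .
\end{equation}

\begin{Lem}\label{lem:cacc}
Let $J$ have length $\ell$ and satisfy $\mu(J)\le A\kappa\ell$, and let $\Phi$ be either $\Phi_J$ or the constant $1$. If $\kappa$ is small enough in terms of $A$, then for $0\le i<m$
\[
\int_J\Phi(y)|f_i|^2\dd t\le2\int_J\Phi(y)|f_i|^2\dd y+C(\kappa\ell)^{2\omega_i+1}+C\kappa^K ,
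\]
where $C$ may depend on $A$.
\end{Lem}
\begin{proof}
Let $\eta'\le\eta$ be a small constant. Divide $J$ into intervals $Q$ of equal length $h$, with $A\kappa\ell/\eta'\le h\le2A\kappa\ell/\eta'$. Then $\mu(Q)\le\mu(J)\le\eta'h$. The Lipschitz bound on $\phi$ gives
\[
\max_Q\Phi(y)\le2^K\min_Q\Phi(y)+(2h/\ell)^K .
\]
By Lemma~\ref{lem:local},
\begin{multline*}
\int_Q\Phi(y)|f_i|^2\dd\mu\le C2^K\eta'\int_Q\Phi(y)|f_i|^2\dd t\\
+C(2h/\ell)^K\int_Q|f_i|^2\dd t+C\mu(Q)h^{2\omega_i},
\end{multline*}
with $C$ independent of $\eta'$. Choose $\eta'$ so that $C2^K\eta'\le\frac12$, and sum over $Q$. Since $f_i$ is bounded and $\dd t=\dd y+\dd\mu$, the lemma follows.
\end{proof}

\subsection{Proof of \eqref{eq:goal}}
Define scales by
\[
\ell_m:=T,\qquad\ell_i:=\ell_{i+1}\,\kappa^{(a_{i+1}-2a_i)/(a_{i+1}-1)} .
\]
Then $\ell_1=T\kappa^\theta$, and $\kappa^K\le(\kappa\ell_i)^{a_i}$ for all $i$.

We construct intervals $J_m\supset\dots\supset J_1$ of lengths $\ell_m,\dots,\ell_1$. With $\Phi_m:=1$ and $\Phi_i:=\Phi_{J_i}$ for $i<m$, they will satisfy
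\begin{equation}\label{eq:H}
\mu(J_i)\le C\kappa\ell_i,\qquad\Big|\int_{J_i}\Psi(y)\dd q_i\Big|\le C(\kappa\ell_i)^{a_i}\quad\text{for }\Psi\in\{\Phi_i,\ \ell_i\Phi_i'\}.
\end{equation}
For $J_m:=[0,T]$ this follows from Lemma~\ref{lem:end}.

Suppose that $J_{i+1}$ has been found. Recall that $\dd q_{i+1}=|f_i|^2\dd y$ and $2\omega_i+1=a_{i+1}$. By Lemma~\ref{lem:cacc} and \eqref{eq:cut}, the integral of $|f_i|^2\dd t$ over the middle third of $J_{i+1}$ is at most $C(\kappa\ell_{i+1})^{a_{i+1}}$. For small $\kappa$, this middle third contains at least $\ell_{i+1}/(6\ell_i)$ non-overlapping intervals of length $\ell_i$. By Markov's inequality, one of them, which we call $J_i$, satisfies both $\mu(J_i)\le C\kappa\ell_i$ and
\[
\int_{J_i}|f_i|^2\dd t\le C(\kappa\ell_{i+1})^{a_{i+1}}\frac{\ell_i}{\ell_{i+1}}=C\kappa^{2a_i}\ell_i^{\,a_{i+1}} .
\]
Let $\Psi\in\{\Phi_i,\ell_i\Phi_i'\}$. We integrate by parts $k_i+1$ times along the curve. This does not require $y$ to be monotone, and there are no boundary terms. By Cauchy--Schwarz,
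\begin{align*}
\Big|\int_{J_i}\Psi(y)\dd q_i\Big|&=\Big|\int_{J_i}\Psi^{(k_i+1)}(y)\,f_i\dd y\Big|\\
&\le C\ell_i^{-k_i-1/2}\,\kappa^{a_i}\ell_i^{\,a_{i+1}/2}=C(\kappa\ell_i)^{a_i}.
\end{align*}
This proves \eqref{eq:H} for all $i$.

Write $J,\ell,\Phi$ for $J_1,\ell_1,\Phi_1$. We claim that
\begin{equation}\label{eq:last}
\Big|\int_J\Phi(y)\dd\xi\Big|+\Big|\int_J\Phi(y)\dd z\Big|\le C(\kappa\ell)^2 .
\end{equation}

\medskip
\textsc{Case $b=2$.}
The first term is bounded directly by \eqref{eq:H}, which also gives $|\int_J\Phi(y)\,x\dd y|\le C(\kappa\ell)^2$. By \eqref{eq:speed}, the total variation of $x$ on $J$ is at most $C\kappa\ell$. Since $\int_J\Phi(y)\dd y\ge c\ell$, it follows that $\sup_J|x|\le C\kappa\ell$. So the second term is at most $\sup_J|x|\int_J|\dot x|\le C(\kappa\ell)^2$.

\medskip
\textsc{Case $b=3$.}
We have $\int_J\Phi(y)\dd\xi=-\int_J\Phi'(y)\dd(I\xi)$; when $m=1$, this uses $\xi(0)=\xi(T)=0$. By \eqref{eq:H}, the first term is at most $C\kappa^3\ell^2$. By \eqref{eq:H} and Lemma~\ref{lem:cacc} with $i=0$, we have $\int_J\Phi(y)|x|^2\dd t\le C(\kappa\ell)^3$. By \eqref{eq:speed}, the second term is then at most
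\[
\Big(\int_J\Phi(y)|x|^2\dd t\Big)^{1/2}\Big(\int_J|\dot x|^2\dd t\Big)^{1/2}\le C(\kappa\ell)^2 .
\]

\medskip
This proves \eqref{eq:last}. Since $\epsilon\dd y=\dd z-\dd\xi$, we get $c\,\epsilon\ell\le C(\kappa\ell)^2$. As $\ell=T\kappa^\theta$, this is \eqref{eq:goal}, and Proposition~\ref{prop:lower} is proved.\qed

\medskip
It remains to turn the proposition into pairs of metrics.

\begin{proof}[Proof of Theorem~\ref{TEO4}]
Write $\sigma_b^*=\sigma_b^*(s)$. Applying a dilation to Proposition~\ref{prop:lower}, we get
\begin{equation}\label{eq:scaled}
d_b(0,e^{L(Y+\beta Z)})\ge L+cL(\beta/L)^{1/\sigma_b^*}\qquad(L\ge1,\ 0<\beta\le1).
\end{equation}
All these points lie at distance comparable to $L$ from $0$. Set $p_L:=e^{L(Y+Z)}$.

(c) Let $d=d_2$, and let $d'$ be given by the $\ell^1$ norm in the basis $X_1,X_2,Y+Z$. Then $B_d=B_{d'}$ and $d'(0,p_L)\le L$, so \eqref{eq:scaled} with $\beta=1$ gives the claim.

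For word metrics, let $S$ consist of $e^{X_1}$, $e^{X_2}$, $e^Y$, $e^{-Y}e^{Y+Z}$ and their inverses, and let $S':=S\cup\{e^{\pm(Y+Z)}\}$. These sets consist of rational points and generate the same lattice of $F$ \cite[Chapter 5]{CG}. They have the same projection to the abelianization. For $L\in\mathbb N$, the $S'$-length of $p_L$ is at most $L$. An $S$-word of length $L+N$ for $p_L$ contains at least $L$ letters $e^Y$, whence $d_2(0,p_L)\le L+CN$. By \eqref{eq:scaled}, $N\ge cL^{1-1/\sigma_2^*}$.

(b) Extend the scalar product of $d_3$ to $\ff$, so that $[\ff,\ff]$ is orthogonal to $X_1,X_2,Y$ and $\|Z\|=1$. Let $d_R$ be the resulting Riemannian metric. Its associated metric is $d_3$, and
\[
d_R(0,e^{L(Y+\beta Z)})\le L\sqrt{1+\beta^2}\le L+\beta^2L/2 .
\]
Take $\beta=\delta L^{-1/(2\sigma_3^*-1)}$. By \eqref{eq:scaled}, the difference $d_3-d_R$ at this point is at least
\[
\big(c\,\delta^{1/\sigma_3^*}-\delta^2/2\big)\,L^{1-2/(2\sigma_3^*-1)} .
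\]
The coefficient is positive if $\delta$ is a small enough constant.

(a) Let $d=d_R$. Let $d'$ be a Riemannian metric for which $X_1,X_2,Y+Z$ are orthonormal and orthogonal to $[\ff,\ff]$. Then $B_d=B_{d'}$ and $d'(0,p_L)\le L$. By \eqref{eq:scaled} and Theorem~\ref{TEO2},
\[
d_R(0,p_L)\ge L+cL^{1-1/\sigma_3^*}-CL^{1-1/(\sigma_3(s)-1/2)} .
\]
The last term is of lower order, because $\sigma_3(s)-\frac12<\sigma_3^*$ by \eqref{eq:gap}.
\end{proof}

\subsection{Concluding remarks}
\noindent(i) We have not determined the exact exponent in every step. The upper bounds allow all chains, while the examples need odd ones, because $I|f|^2$ has odd weight. The first undecided cases are $s=6$ in Theorem~\ref{TEO3}, where the optimal exponent lies in $[5/9,7/12]$, and $s=8$ in Theorems~\ref{TEO1} and~\ref{TEO2}. By \eqref{eq:gap}, if the optimal exponent is written as $1-1/\sigma$, then $\sigma$ is known to within $2/5$ in every step.

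\smallskip
\noindent(ii) Theorem~\ref{TEO4} concerns the difference of two metrics at the same points. It gives no lower bound for Gromov--Hausdorff distances, so it does not decide the version of the square-root conjecture that \cite{BL} states for those.

\smallskip
\noindent(iii) Theorems~\ref{TEO1}--\ref{TEO3} hold in all simply connected nilpotent groups of the stated step. Corollary~\ref{COR} is restricted to Carnot groups, because otherwise the metric of the asymptotic cone is invariant for a different group law. For that comparison see \cite{Gia,LNT}.

\appendix
\section{The exponents}\label{app}

The $i$-th term of $\theta(\mathbf a)$ can be written as $1-\frac{2a_i-1}{a_{i+1}-1}$.

\begin{proof}[Proof of \eqref{eq:gap}]
Given a chain, subtract $1$ from every even entry $a_i$ with $i\ge2$. The result is an odd chain. Lowering $a_i$ increases the $i$-th term. Lowering an even $a_{i+1}$ decreases it by at most
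\[
\frac{2a_i-1}{(a_{i+1}-1)(a_{i+1}-2)}\le\frac1{a_{i+1}-1}\le\frac1{2a_i+1}\le\frac1{5\cdot2^{i-1}} .
\]
The total loss is at most $2/5$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:log}]
Set $r_i:=(a_{i+1}-1)/(a_i-1)>2$. The $i$-th term is at most $1-2/r_i\le c_*\log r_i$. Summing, we get $\sigma_b(s)\le2+c_*\log(s-1)$.

Conversely, let $q_*=5.35\dots$ realize $c_*$, and set $a_{i+1}:=\lceil q_*a_i\rceil$. Each term is at least $1-2a_i/a_{i+1}\ge1-2/q_*=c_*\log q_*$. Since $a_i\le Cq_*^i$, the chain has at least $\log s/\log q_*-C$ entries not exceeding $s$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:small}]
Deleting the entry $a$ from a chain $(b,a,a',\dots)$ does not decrease $\theta$, provided that
\[
2(a-b)(a-1)-(a'-1)(a-2b)\ge0 .
\]
If $b=2$ and $a'\le21$, the left-hand side is at least $2(a-6)(a-7)$, which is nonnegative for integer $a$. If $b=3$ and $a'\le32$, it is at least $2a^2-39a+192>0$. In these ranges the maximum is therefore attained by the chain $(b)$ if $s\le2b$, and by $(b,s)$ otherwise. The latter is odd when $s$ is.
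\end{proof}

\end{document}
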